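\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathsf H}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}

\title[Scattering for the Dirac--Klein--Gordon system]{Scattering for the Dirac--Klein--Gordon system in the charge class in two spatial dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Dirac--Klein--Gordon system on $\R^{1+2}$ is known to be globally well-posed in the charge class $L^2\times H^{1/2}\times H^{-1/2}$. For masses $0<m<2M$, we prove that small solutions in this class are bounded and scatter. No weight, symmetry or additional regularity is assumed, and the space is critical for the Lorentz group. The $V^2$ type spaces alone do not seem to give the required bilinear estimate. Adapting an idea of Kato and Tsugawa, we intersect them with a space which has its own retarded estimate. Here this space is $L^\infty_tL^2_x$, taken in all Lorentz frames at once.
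\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the Dirac--Klein--Gordon system
\begin{equation}\label{DKG}
\begin{cases}
i\p_t\psi=(-i\alpha\cdot\nabla+M\beta)\psi-\phi\beta\psi, \qquad t\in\R,\ x\in\R^2,\\
\p_t^2\phi-\Delta\phi+m^2\phi=\bar\psi^T\beta\psi,\\
(\psi,\phi,\p_t\phi)(0)\in \mathcal H:=L^2(\R^2)\times H^{1/2}(\R^2)\times H^{-1/2}(\R^2).
\end{cases}
\end{equation}
It models the Yukawa interaction of a $\C^2$ valued spinor $\psi$ and a real meson field $\phi$. The matrices $\alpha_1,\alpha_2,\beta$ are Hermitian, anticommute and have square $1$, and the bar denotes complex conjugation. The space $\mathcal H$ is called the charge class.

By a unitary change of basis and a dilation, we may assume that $\alpha_1,\alpha_2$ are real, $\beta$ is purely imaginary and $M=1$. Put $\HH:=-i\alpha\cdot\nabla+\beta$, $\D:=i\p_t-\HH$, $\Omega:=(m^2-\Delta)^{1/2}$ and
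\[
w_\pm:=-\tfrac12\Omega^{1/2}(\phi\pm i\Omega^{-1}\p_t\phi),\qquad w:=(w_+,w_-),\qquad \vp_w:=\Omega^{-1/2}(w_++w_-).
\]
Then \eqref{DKG} becomes the following system, with data in $L^2$ and $w_-=\overline{w_+}$:
\begin{equation}\label{red}
\D\psi=\vp_w\beta\psi,\qquad (i\p_t\mp\Omega)w_\pm=\pm\tfrac12\Omega^{-1/2}(\bar\psi^T\beta\psi).
\end{equation}
The charge class is critical for the long time problem in the following sense. Lorentz boosts preserve the $\mathcal H$ norm of a free solution, as well as $\|\phi\|_{L^4(\R^{1+2})}$. On the other hand, for every $s<0$ they make its $H^s\times H^{s+1/2}\times H^{s-1/2}$ norm arbitrarily small. We prove scattering at this critical regularity.

\begin{thm}\label{main}
Let $0<m<2M$. There is $\delta>0$ such that, for data of norm at most $\delta$ in $\mathcal H$, the solution of \eqref{DKG} is bounded in $\mathcal H$ on $\R$ and scatters in $\mathcal H$ as $t\to\pm\infty$. The solution is Lipschitz continuous with respect to the data, uniformly in $t\in\R$.
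\end{thm}

\begin{rem}
The condition $0<m<2M$ is the non-resonance condition of \cite{BB,BH}. It allows equal masses. We make no claim for $m\ge 2M$ or for vanishing masses.
\end{rem}

Propositions \ref{P1} and \ref{P2} give the detailed statement. Let us recall earlier work on \eqref{DKG}. D'Ancona, Foschi and Selberg \cite{DFS,DFS2} found the complete null structure and proved local well-posedness below the charge class. Gr\"unrock and Pecher \cite{GP} proved global well-posedness in $\mathcal H$, and Selberg and Tesfahun \cite{ST} proved uniqueness in $C([0,T];\mathcal H)$. These results do not describe the behavior as $t\to\infty$. For smooth data with spatial decay, see \cite{DLMY} and the references therein. The closest result is that of Bejenaru and Borges \cite{BB}. They proved small data scattering for $0<m<2M$ in unweighted Sobolev spaces. To our knowledge their regularity, about half a derivative above $\mathcal H$, is the lowest previously reached. For non-resonant scalar Klein--Gordon equations in $H^{1/2}$ see Schottdorf \cite{Sch}, and for \eqref{DKG} in three dimensions see \cite{BH,CH,W}.

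The main difficulty is the interaction of a scalar wave and a spinor wave of frequency $\la$ which produces a spinor of frequency $\mu\ll\la$. Suppose that the two waves have almost the same velocity. Then the null form has size $\mu^{-1}$ and the modulation of the output has size $\mu^{-1}$. The Strichartz estimate bounds the $V^2$ type norm of the output only by
\[
\la^{-1/2}\cdot\mu^{-1}\cdot\mu^{1/2}\cdot\la=(\la/\mu)^{1/2}.
\]
When $m=M$, transversality does not reduce this loss. We therefore separate this part $\chi$ of the solution, in the spirit of the normal form method \cite{Sh}. We write it as a sum of pieces, each of which belongs to $L^{4/3}_tL^4_x$ in its own Lorentz frame. The cubic term $\phi\chi$ is then a sum of $L^1_tL^2_x$ functions in different frames. To pair it with a spinor, we need the $L^\infty_tL^2_x$ norm of that spinor in every frame. We call this the $E$ norm. We do not know how to bound it by a $V^2$ type norm.

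Kato and Tsugawa \cite{KT} met an obstruction of this kind for the Zakharov system, where the missing norm was the endpoint Strichartz norm. They worked in the intersection of the two spaces and estimated the second norm by its own retarded estimate, instead of using the $U^2$--$V^2$ duality of \cite{KoT,HHK} alone. We do the same with $E$, and with a further norm $Z$ dual to the bad interaction; see Definition \ref{defX}. The retarded estimate for $E$ is the conservation law for the Dirac current. The variational Carleson theorem \cite{OSTTW} allows us to pass from a moving frame back to the original one. Energy norms in adapted frames go back to Tataru \cite{Ta} and were used for cubic Dirac equations in \cite{BH2,BC}. Our spaces $Y^q$ are modeled on those of Herr, Tataru and Tzvetkov \cite{HTT} on the torus. For another recent augmentation of $V^2$, see \cite{Be}.

Section 2 contains the function spaces, the decomposition of the nonlinearity and the trilinear estimate. In Section 3 we estimate the Duhamel terms. In Section 4 we state Theorem \ref{main} precisely and prove it.

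\section{Notations and preliminary lemmas}
Implicit constants depend only on $m\in(0,2)$. We fix
\[
p:=20/9,
\]
and define $q^*$ by $1/q+1/q^*=1/2$. The numbers $\la,\mu,\rho\ge1$ are dyadic. $P_\la$ and $P_{\le\la}$ are smooth Littlewood--Paley projections, with $P_1=P_{\le1}$, and $P_R$ is the sharp projection to a set $R$ of spatial frequencies. Plane waves are written $e^{i(x\cdot\xi-t\tau)}$. We put $\LR{\xi}_0:=(m^2+|\xi|^2)^{1/2}$, $\LR{\xi}_1=\LR{\xi}_2=\LR{\xi}:=(1+|\xi|^2)^{1/2}$ and
\[
\Pi_\pm(\xi):=\tfrac12\big(1\pm\LR{\xi}^{-1}(\alpha\cdot\xi+\beta)\big),\qquad \Pi^\om:=\tfrac12(1+\alpha\cdot\om)\quad(\om\in S^1).
\]
The projection $\Pi^\om$ is real and symmetric, and $\Pi^\om\beta\Pi^\om=0$. We use the bilinear forms
\[
\LR{G,z}:=\int z^TG\,dxdt,\qquad \Lambda(w,z_1,z_2):=\int\vp_w\,z_2^T\beta z_1\,dxdt=-\Lambda(w,z_2,z_1).
\]
The operator $\D$ is antisymmetric for $\LR{\cdot,\cdot}$, and $\ker\D$ is invariant under complex conjugation.

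A \emph{wave} of sign $s$ and index $j\in\{0,1,2\}$ is a scalar or vector valued function $u$, right-continuous in $t$ with values in $L^2$, to which we attach the profile $e^{ist\LR{D}_j}u(t)$. Its velocity at the frequency $\xi$ is $s\xi/\LR{\xi}_j$. The components $w_\pm$ (index $0$) and $\Pi_\pm\psi$ (index $1$ or $2$) are waves of sign $\pm$. The profiles of $w$ and $\psi$ are formed from those of their components. The operator $Q_{<d}$ multiplies the time Fourier transform of the profile by an even smooth cutoff to $[-d,d]$ which equals $1$ on $[-d/2,d/2]$, and $Q_{\ge d}:=1-Q_{<d}$.

\begin{defn}
If $u$ has the profile $f$, we put
\begin{gather*}
\|u\|_{V^q}:=\sup_t\|f(t)\|_{L^2}+\sup_{t_0<\dots<t_K}\Big(\sum_k\|f(t_k)-f(t_{k-1})\|_{L^2}^q\Big)^{1/q},\\
\|u\|_{Y^q}:=\sup_{\{R_i\}}\Big(\sum_i\|P_{R_i}u\|_{V^q}^2\Big)^{1/2},
\end{gather*}
where $\{R_i\}$ ranges over finite families of disjoint Borel sets.
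\end{defn}
Clearly $Y^2\subset V^2\cap Y^p$ and $Y^p\subset V^p$. The next facts are standard; see \cite[Section 2]{HHK} and \cite{HHK2}.

\begin{prop}\label{V}
Let $1\le q<\infty$ and $u\in V^q$.\\
(i) The profile of $u$ has one-sided limits everywhere, and limits at $\pm\infty$.\\
(ii) $\|Q_{<d}u\|_{V^q}+d^{1/q}\|Q_{\ge d}u\|_{L^q_tL^2_x}\lec\|u\|_{V^q}$.\\
(iii) We can write $u=\sum_{n\ge0}u_n$, where the profile of $u_n$ is a step function with $O(2^n)$ steps, of size $O(2^{-n/q}\|u\|_{V^q})$ in $L^2$. The $u_n$ have frequencies in the same set as $u$.
\end{prop}
By (ii) and Bernstein's inequality, if $u$ has frequencies in a set $R$, then
\begin{equation}\label{mod}
\|Q_{\ge d}u\|_{L^q_tL^{\tilde q}_x}\lec|R|^{1/2-1/\tilde q}d^{-1/q}\|u\|_{V^p}\qquad(q\ge p,\ \tilde q\ge2).
\end{equation}

\begin{lem}\label{dual}
If $\D u=G\in L^1_{loc}(\R;L^2)$ and $u(0)=0$, then $\|u\|_{Y^2}\lec\sup|\LR{G,z}|$. The supremum is taken over $z$ with $\|z\|_{Y^2}\le1$ and with bounded support in time and in frequency. The same holds for the equation of $w$, with the pairing $\int(G_+\bar z_++G_-\bar z_-)$.
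\end{lem}
\begin{proof}
Take disjoint bounded sets $R_i$ and times $t_{i,0}<t_{i,1}<\cdots$. Let $f_{i,k}$ be the increments of the profile of $P_{R_i}u$ at these times. Let $\bar z$ have the profile $\sum_{i,k}\mathbf 1_{[t_{i,k-1},t_{i,k})}f_{i,k}$. Then $|\LR{G,z}|=\sum\|f_{i,k}\|_{L^2}^2$. By orthogonality $\|P_R\bar z\|_{V^2}^2\lec\sum\|P_Rf_{i,k}\|_{L^2}^2$ for every $R$. Hence $\|z\|_{Y^2}^2\lec\sum\|f_{i,k}\|_{L^2}^2$, and the claim follows.
\end{proof}

\begin{defn}
A \emph{frame} is a pair $\ell=(\om,\theta)\in S^1\times(0,1]$. We write $u^\ell$ for the function $u$ expressed in the coordinates $(t',x')$ given by
\[
t'\pm x'\cdot\om=\theta^{\pm1}(t\pm x\cdot\om),\qquad x'\cdot\om^\perp=x\cdot\om^\perp.
\]
With $B_\ell:=\theta^{1/2}\Pi^\om+\theta^{-1/2}\Pi^{-\om}$, we put
\[
\|\psi\|_E:=\sup_\ell\|B_\ell\psi^\ell\|_{L^\infty_tL^2_x},\qquad \|G\|_{E'_\ell}:=\|B_\ell^{-1}G^\ell\|_{L^1_tL^2_x}.
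\]
\end{defn}
This change of variables preserves volume, and $|\LR{G,\psi}|\le\|G\|_{E'_\ell}\|\psi\|_E$. The frequencies transform by $\tau'\pm\xi'\cdot\om=\theta^{\pm1}(\tau\pm\xi\cdot\om)$. A direct computation gives
\begin{equation}\label{cov}
B_\ell^{-1}\beta=\beta B_\ell,\qquad \D(B_\ell\psi^\ell)=B_\ell^{-1}(\D\psi)^\ell.
\end{equation}
Put $\Gamma:=(\theta^{-1}+\theta)/2$, $\varsigma:=(1-\theta^2)/(1+\theta^2)$ and $A:=1-\varsigma\alpha\cdot\om$. Then $t'=\Gamma(t-\varsigma x\cdot\om)$ and $B_\ell^2=\Gamma A$, so that
\begin{equation}\label{graph}
\begin{split}
\|B_\ell\psi^\ell(\Gamma t_0)\|_{L^2}&=\|A^{1/2}\psi(t_0+\varsigma x\cdot\om,x)\|_{L^2_x},\\
\|G\|_{E'_\ell}&=\int\|A^{-1/2}G(t_0+\varsigma x\cdot\om,x)\|_{L^2_x}\,dt_0.
\end{split}
\end{equation}
Thus $\|\psi\|_E^2$ is the essential supremum of the flux of the current $(|\psi|^2,\bar\psi^T\alpha\psi)$ through spacelike planes. Since this current transforms as a vector, $\|B_\ell\psi^\ell\|_E=\|\psi\|_E$.

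For a wave of sign $s$ and index $j$, the energy in the frame $\ell$ is $h_\ell(\xi):=\Gamma(\LR{\xi}_j-\varsigma s\xi\cdot\om)$. For $|\xi|\sim\la$ we have
\begin{equation}\label{h}
h_\ell(\xi)\sim\frac\la\theta\Big(\theta^2+\la^{-2}+\Big|\frac{s\xi}{|\xi|}-\om\Big|^2\Big).
\end{equation}
Moreover, $\Pi_s\alpha\Pi_s=s\xi\LR{\xi}^{-1}\Pi_s$ implies, for spinor waves,
\begin{equation}\label{BPi}
\|B_\ell\Pi_s(\xi)\|^2=h_\ell(\xi)/\LR{\xi}.
\end{equation}

We will use the $L^2$ case of the variational Carleson theorem \cite[Theorem 1.2]{OSTTW}.
\begin{prop}\label{Carleson}
For $q>2$ and $g\in L^2(\R)$,
\[
\Big\|\sup_{y_0<\dots<y_K}\Big(\sum_k\Big|\int_{y_{k-1}}^{y_k}e^{-iy\zeta}g(y)\,dy\Big|^q\Big)^{1/q}\Big\|_{L^2_\zeta}\lec_q\|g\|_{L^2}.
\]
\end{prop}

\begin{lem}\label{ret}
Let $\D u=G\in L^1_tL^2_x$, and assume that the profile of $u$ vanishes at $0$, at $\infty$ or at $-\infty$. Then, for every frame $\ell$,
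\[
\|u\|_{V^2}+\|u\|_{Y^p}+\|u\|_E\lec\|G\|_{E'_\ell}.
\]
If $\D u=0$, then $\|u\|_E=\|u(0)\|_{L^2}$.
\end{lem}
\begin{proof}
By density we may assume that $G$, respectively $u(0)$, is in $C_c^\infty$. The divergence of the current of $u$ is $2\operatorname{Im}(\bar u^TG)$, so the divergence theorem gives the last claim. If the profile vanishes at $\pm\infty$, it gives $\|u\|_E^2\le2\|u\|_E\|G\|_{E'_\ell}$. The remaining case follows by subtracting a free solution.

For the other two norms, the case $\theta=1$ is Minkowski's inequality. Let $\theta<1$ and, without loss of generality, $\om=(1,0)$. Let $g_{t_0}(x_1,\xi_2)$ be the Fourier transform in $x_2$ of $A^{-1/2}G(t_0+\varsigma x_1,x)$, and put $\zeta:=\xi_1-\varsigma s\LR{\xi}$. The increment over $[t_1,t_2]$ of the profile of $\Pi_su$, at the frequency $\xi$, is
\[
-i\int e^{ist_0\LR{\xi}}\,\Pi_s(\xi)A^{1/2}\int_{t_1<t_0+\varsigma x_1<t_2}e^{-ix_1\zeta}g_{t_0}(x_1,\xi_2)\,dx_1\,dt_0.
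\]
By \eqref{BPi}, $\|\Pi_s(\xi)A^{1/2}\|^2=\p\zeta/\p\xi_1>0$. We use Minkowski's inequality in $t_0$ and change the variable $\xi_1$ to $\zeta$. Plancherel's theorem then bounds the $V^2$ norm by $\int\|g_{t_0}\|_{L^2}dt_0\sim\|G\|_{E'_\ell}$. Proposition \ref{Carleson} gives the same bound for the $L^2_\xi$ norm of the $p$-variation in $t$ at fixed $\xi$. As $p\ge2$, this quantity dominates $\|u\|_{Y^p}$.
\end{proof}

Recall the Strichartz estimate for the Klein--Gordon equation on $\R^2$ (see e.g.\ \cite{KSV}):
\begin{equation}\label{Str}
\|e^{it\LR{D}_j}f\|_{L^q_tL^{q^*}_x}\lec_q\|f\|_{H^{2/q}},\qquad 2<q\le\infty.
\end{equation}

\begin{lem}\label{frames}
Let $u$ be a wave and $\ell$ a frame.\\
(i) $\|u\|_{L^4_{t,x}}\lec\|\LR{D}^{1/2}u\|_{V^p}$. In particular $\|\vp_w\|_{L^4_{t,x}}\lec\|w\|_{V^p}$.\\
(ii) Assume $\LR{\xi}\sim\la$ and $h_\ell(\xi)\sim N$ for the frequencies of $u$, and put $\check u:=(N/\la)^{1/2}u^\ell$. Then
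\[
\|\check u\|_{L^q_tL^{q^*}_x}\lec N^{2/q}\|u\|_{V^p},\qquad 5/2\le q\le10.
\]
(iii) Assume in addition that the corresponding points $(s\LR{\xi}_j,\xi)$ form a set of diameter $O(\rho)$ in the frame $\ell$, where $\rho\lec N$. Then
\[
\|\check u\|_{L^{10/3}_tL^\infty_x}\lec\rho\,(N/\rho)^{13/30}\|u\|_{V^p}.
\]
\end{lem}
\begin{proof}
It is enough to treat free waves. Indeed, if $u_n$ is as in Proposition \ref{V} (iii), then $|u_n|\le(\sum_k|u_{n,k}|^{5/2})^{2/5}$ pointwise, with $O(2^n)$ free waves $u_{n,k}$. All the Lebesgue exponents are at least $5/2$. So Minkowski's inequality produces a factor $2^{2n/5-n/p}$, which is summable.

The integral $\int\LR{\xi}_j|\hat u|^2d\xi$ is Lorentz invariant for free waves. Hence $\check u$ is a free wave of frequency $\sim N$ with $\|\check u(0)\|_{L^2}\sim\|u(0)\|_{L^2}$, and (i) and (ii) follow from \eqref{Str}.

For (iii), let $\|u(0)\|_{L^2}=1$. By (ii) and Bernstein's inequality, $\|\check u\|_{L^{5/2}_tL^\infty_x}\lec\rho(N/\rho)^{4/5}$. Splitting $\check u$ in two, we may assume $|\xi_2|\le|\xi_1|$ for its frequencies. There $\p_{\xi_2}^2\LR{\xi}_j\sim1/N$. For fixed $\xi_1$, van der Corput's lemma and the $TT^*$ argument give an $L^2\to L^4_tL^\infty_{x_2}$ bound $O(N^{1/4})$. The Cauchy--Schwarz inequality in $\xi_1$ yields
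\[
\|\check u\|_{L^4_tL^\infty_x}\lec\rho^{1/2}N^{1/4}\le\rho(N/\rho)^{1/4}.
\]
We interpolate these two bounds with the weights $1/3$ and $2/3$.
\end{proof}

\begin{lem}\label{trans}
Let $u,u'$ be waves with frequencies in convex sets $R\subset\{|\xi|\lec\la\}$ and $R'\subset\{|\xi|\lec\la'\}$. Assume that, for a unit vector $e$, the $e$ components of their velocities differ by at least $\gamma$ on $R\times R'$. If $\operatorname{diam}R\lec l$, then
\[
\|uu'\|_{L^2_{t,x}}\lec(l/\gamma)^{3/8}(\la\la')^{1/8}\|u\|_{V^p}\|u'\|_{V^p}.
\]
\end{lem}
\begin{proof}
Fix $\xi\cdot e^\perp$. The map which sends $(\xi\cdot e,\xi')$ to the sum of the two space-time frequencies is injective, with Jacobian at least $\gamma$. By the Cauchy--Schwarz inequality, free waves satisfy the estimate with the constant $(l/\gamma)^{1/2}$. For the pieces in Proposition \ref{V} (iii), we obtain from this and from \eqref{Str} with $q=4$
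\[
\|u_nu'_k\|_{L^2}\lec2^{-(n+k)/p}\min\big\{2^{(n+k)/2}(l/\gamma)^{1/2},\,2^{(n+k)/4}(\la\la')^{1/2}\big\}\|u\|_{V^p}\|u'\|_{V^p}.
\]
The geometric mean with the weights $3/4$ and $1/4$ is summable, since $7/16<1/p$.
\end{proof}

Next we study the resonance function. Let $\xi_0+\xi_1+\xi_2=0$ and $\Phi:=\sum_js_j\LR{\xi_j}_j$. The letters $a,b,c$ denote a permutation of $0,1,2$, and $\om_j:=s_j\xi_j/|\xi_j|$.

\begin{lem}\label{res}
If $s_b=-s_c$, then
\[
2\LR{\xi_a}_a|\Phi|\ge\LR{\xi_a}_a^2-(\LR{\xi_b}_b-\LR{\xi_c}_c)^2\gec1+|\xi_b||\xi_c||\om_b-\om_c|^2.
\]
\end{lem}
\begin{proof}
Let $m_0=m$ and $m_1=m_2=1$. We have $\LR{\xi_b}_b\LR{\xi_c}_c\ge m_bm_c+|\xi_b||\xi_c|$. So the middle expression is at least
\[
m_a^2-(m_b-m_c)^2+|\xi_b||\xi_c||\om_b-\om_c|^2,
\]
and $m_a>|m_b-m_c|$ because $0<m<2$. The first inequality follows by factorization.
\end{proof}

We now choose a small dyadic $r_0$, a large $C_0$ and a small $c_0$, in this order.

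\begin{defn}
Let $\la_b,\la_c\ge2$ satisfy $r_0<\la_b/\la_c<1/r_0$, put $\la:=\max\{\la_b,\la_c\}$, and let $s_b=-s_c$. We subdivide $S^1\times S^1$ successively into products $\kappa_b\times\kappa_c$ of dyadic arcs of length $2\pi\rho/\la$, for $\rho=\la,\la/2,\dots$. We stop when $\operatorname{dist}(\kappa_b,\kappa_c)\ge C_0\rho/\la$ or $\rho=1$. Each resulting product, together with $\la_b,\la_c,s_b$, is called a \emph{tile} $T$.

For $j=b,c$, let $R_j$ be the set of $\xi_j$ in the support of the symbol of $P_{\la_j}$ with $\om_j\in\kappa_j$. We fix $\om\in\kappa_c$. If $\kappa_b\cup\kappa_c$ lies in an arc of length $1$, we call $T$ \emph{narrow} and put $\epsilon_T:=\rho^{-3/8}$. Otherwise we put $\epsilon_T:=1$.
\end{defn}
We have $\operatorname{dist}(\kappa_b,\kappa_c)\lec\rho/\la$, so each arc occurs in $O(1)$ products. A tile which is not narrow has $\rho\sim\la$. If $R_b+R_c$ meets $\{|\xi|\le2r_0\la\}$ and $r_0\la\ge1$, then $T$ is narrow.

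\begin{lem}\label{tile}
Let $T$ be a tile, $\mu\lec\la$ and $r:=\mu/\la$. Let $\xi_b\in R_b$, $\xi_c\in R_c$ and $|\xi_a|\le2\mu$.\\
(i) We have $\rho\lec\mu$, and $|\xi_j\cdot\om^\perp|\lec\rho$ for all $j$. For $j=b,c$,
\[
0\le\LR{\xi_j}_j-s_j\xi_j\cdot\om\lec\rho^2/\la,\qquad\|\Pi_{s_j}(\xi_j)-\Pi^\om\|\lec\rho/\la.
\]
(ii) Let $\LR{\xi_a}\sim\mu$. Then $|\Phi|\gec\rho^2/\mu$. If $s_a\xi_a\cdot\om\le0$, then $|\Phi|\gec\mu$. Otherwise $\|\Pi_{s_a}(\xi_a)-\Pi^\om\|\lec\rho/\mu$.\\
(iii) Let $u_a,u_b,u_c$ be waves of norm $1$ in $V^p$, with frequencies in
\[
R_a:=\{\xi\in-(R_b+R_c):\LR{\xi}\sim\mu\},\quad R_b,\quad R_c,
\]
respectively. Then
\[
\|u_bu_c\|_{L^2}\lec\epsilon_T\la,\qquad\|u_au_b\|_{L^2}+\|u_au_c\|_{L^2}\lec\epsilon_Tr^{1/6}(\mu\la)^{1/2}.
\]
\end{lem}
\begin{proof}
Part (i) follows from $|\xi_a|\gec\la|\om_b-\om_c|$ and $|\om_j-\om|+\la^{-1}\lec\rho/\la$ for $j=b,c$.

The first bound in (ii) is Lemma \ref{res}, and it implies the second one when $\rho\sim\mu$. When $\rho\ll\mu$, we use (i) and $\Phi=\sum_js_j(\LR{\xi_j}_j-s_j\xi_j\cdot\om)$. The last bound holds because $|\xi_a\cdot\om^\perp|+1\lec\rho$.

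For (iii), Lemma \ref{frames} with $\theta=1$ gives $\|u_bu_c\|_{L^2}\lec\la$ and
\begin{equation}\label{HL}
\|u_au_c\|_{L^2}\le\|u_a\|_{L^3_tL^6_x}\|u_c\|_{L^6_tL^3_x}\lec\mu^{2/3}\la^{1/3}=r^{1/6}(\mu\la)^{1/2}.
\end{equation}
So we may assume that $T$ is narrow and $\rho>1$. On $R_c$ we have $|\xi\cdot\om^\perp|\lec\rho$, with a constant independent of $C_0$. On $R_b$, and hence on $R_a$, the quantity $\xi\cdot\om^\perp$ has a constant sign and modulus $\gec C_0\rho$. These bounds pass to the convex hulls. Lemma \ref{trans} with $e=\om^\perp$ applies to $(u_b,u_c)$ with $(l,\gamma)\sim(\la,\rho/\la)$, and to $(u_a,u_c)$ with $(l,\gamma)\sim(\mu,\rho/\mu)$. It gives $\la\rho^{-3/8}$ and $(r/\rho)^{3/8}(\mu\la)^{1/2}$. The pair $(u_a,u_b)$ is symmetric.
\end{proof}

We can now isolate the bad interaction. Let $w\in Y^p$ and let $z\in Y^p$ be a spinor. For a tile $T$ with $b=0$, put
\begin{gather*}
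u_T:=\Omega^{-1/2}P_{R_b}P_{\la_b}w_{s_b},\qquad v_T:=P_{R_c}P_{\la_c}\Pi_{s_c}z,\\
d_\mu:=c_0\rho^2/\mu,\qquad G_{T,\mu}:=(Q_{<d_\mu}u_T)\,\beta\,Q_{<d_\mu}v_T.
\end{gather*}
With $\mu_*:=r_0\la$, we define
\begin{equation}\label{F}
\begin{split}
F(w,z)&:=\sum_T\sum_{\mu\le\mu_*}P_\mu G_{T,\mu}\\
&=\sum_{T:\,\mu_*\ge1}\Big(P_{\le\mu_*}G_{T,\mu_*}+\sum_{\mu<\mu_*}P_{\le\mu}(G_{T,\mu}-G_{T,2\mu})\Big).
\end{split}
\end{equation}
We write $G_{T,\mu}-G_{T,2\mu}$ as a sum of two products, each containing $Q_{<d_\mu}-Q_{<d_{2\mu}}$ on one factor. In each term with $P_{\le\mu}$, we also cut $R_b$ and $R_c$ into pieces $R$ and $R'$ on which $|\xi|$ ranges over an interval of length $\mu$. These pieces have area $O(\mu\rho)$, and each $R$ interacts with $O(1)$ pieces $R'$. Discarding the terms which vanish by their supports, we obtain
\[
F(w,z)=\sum_\nu F_\nu,\qquad F_\nu=F_\nu(w,z)=P_{\le\mu}(u_\nu\beta v_\nu).
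\]
Each index $\nu$ carries a narrow tile, numbers $\mu\gec\rho$ and $r=\mu/\la$, and the frame
\[
\ell_\nu:=(\om,\min\{1,\rho/\mu\}).
\]
Put $c_\nu:=\|P_Rw\|_{V^p}\|P_{R'}z\|_{V^p}$. For fixed $r$ and $\rho$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{csum}
\sum_{\nu\text{ with given }r,\rho}c_\nu\lec\|w\|_{Y^p}\|z\|_{Y^p}.
\end{equation}

By Lemmas \ref{res} and \ref{tile} (i), since $c_0$ is small, the Fourier support of $F_\nu$ satisfies
\begin{equation}\label{supp}
|\xi|\lec\mu,\quad|\xi\cdot\om^\perp|\lec\rho,\quad|\tau-\xi\cdot\om|\lec\rho^2/\mu,\quad\LR{\xi}^2-\tau^2\sim\rho^2.
\end{equation}
In particular $F_\nu\in L^2_{t,x}$ has its modulation bounded from below. Thus $\chi_\nu:=\D^{-1}F_\nu$ is well defined by a Fourier multiplier. For $u\in V^2$ we may define $\LR{F_\nu,u}:=\LR{F_\nu,Q_{\ge d}u}$ with any sufficiently small $d$, and then
\begin{equation}\label{parts}
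\LR{F_\nu,u}=-\LR{\D u,\chi_\nu}\qquad\text{if }\D u\in L^1_tL^2_x.
\end{equation}

\begin{defn}\label{defX}
For a spinor $u$, we put
\begin{gather*}
\|u\|_Z:=\sup\Big\{\sum_\nu|\LR{F_\nu(w,z),u}|:\|w\|_{Y^p}\le1,\ \|z\|_{Y^p}\le1\Big\},\\
\|u\|_X:=\|u\|_{V^2}+\|u\|_{Y^p}+\|u\|_E+\|u\|_Z.
\end{gather*}
$X$ is the space of $u\in C(\R;L^2)$ with $\|u\|_X<\infty$.
\end{defn}
The $X$ norm is invariant under complex conjugation. It is lower semicontinuous on bounded sequences of $X$ which converge weakly in $L^2$ at every time. For $E$ this follows by duality, and for $Z$ from the weak convergence of $Q_{\ge d}u_n$ in $L^2_{t,x}$. In particular $X$ is complete. Free solutions satisfy $\|u\|_Z=0$ and $\|u\|_X\sim\|u(0)\|_{L^2}$.

\begin{lem}\label{atom}
(i) With $\ell=\ell_\nu$,
\[
\|B_\ell\chi_\nu^\ell\|_{L^{4/3}_tL^4_x}+\|\chi_\nu\|_E\lec(r/\rho)^{1/16}c_\nu.
\]
(ii) If $F'_{\nu'}=F_{\nu'}(w',z')$, then
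\[
\sum_{\nu,\nu'}|\LR{F'_{\nu'},\chi_\nu}|\lec\|w\|_{Y^p}\|z\|_{Y^p}\|w'\|_{Y^p}\|z'\|_{Y^p}.
\]
\end{lem}
\begin{proof}
We start with a normalization. Let $\ell$ be any frame such that $h_\ell\sim N$ for the frequencies of both $u_\nu$ and $v_\nu$. Put $u:=\la^{1/2}u_\nu$ and $v:=(\la/N)^{1/2}\beta B_\ell v_\nu$. By \eqref{BPi} and homogeneity, we may assume that $c_\nu=1$ and that these waves have norm $O(1)$ in $V^p$. The operator $P_{\le\mu}$ is an average of translations with bounded total mass. So by \eqref{cov}, every mixed Lebesgue norm satisfies
\begin{equation}\label{norm}
\|B_\ell^{-1}F_\nu^\ell\|\lec N^{-1/2}\|\check u\check v\|.
\end{equation}
If $\mu<\mu_*$, one factor carries $Q_{\ge d_{2\mu}}-Q_{\ge d_\mu}$. The argument is the same for either factor, so suppose it is $u$. Then \eqref{mod} gives
\begin{equation}\label{hi}
\|u\|_{L^3_tL^6_x}\lec\mu^{2/3}\rho^{-1/3},\quad\|u\|_{L^4_{t,x}}\lec\mu^{1/2},\quad\|u\|_{L^p_{t,x}}\lec\mu^{1/2}\rho^{1/2-3/p}.
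\end{equation}

(i) Let $\ell=\ell_\nu$. By \eqref{h}, $N\sim\rho/r$ and $N/\la\sim\rho/\mu$. By \eqref{supp}, the function $\tilde F:=B_\ell^{-1}F_\nu^\ell$ has Fourier support in
\[
\{|(\tau,\xi)|\lec\rho,\ \LR{\xi}^2-\tau^2\sim\rho^2\}.
\]
The symbol of $\D^{-1}$ is $(\tau+\alpha\cdot\xi+\beta)/(\tau^2-\LR{\xi}^2)$. We multiply it by a smooth cutoff to this set and rescale by $\rho$. This shows that $B_\ell\chi_\nu^\ell=\D^{-1}\tilde F$ is the convolution of $\tilde F$ with a kernel of $L^1$ norm $O(\rho^{-1})$. By the invariance of $E$, \eqref{graph} and Bernstein's inequality in $t$ at fixed $x$, we also have $\|\chi_\nu\|_E\lec\rho^{1/2}\|B_\ell\chi_\nu^\ell\|_{L^2_{t,x}}$. It therefore suffices to prove
\begin{equation}\label{goal}
\rho^{-1}\|\tilde F\|_{L^{4/3}_tL^4_x}+\rho^{-1/2}\|\tilde F\|_{L^2_{t,x}}\lec(r/\rho)^{1/16}.
\end{equation}

First let $\mu=\mu_*$, so that $r\sim1$ and $N\sim\rho$. By \eqref{norm} and Lemma \ref{tile} (iii),
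\[
\|\tilde F\|_{L^2}\lec N^{1/2}\la^{-1}\|uv\|_{L^2}\lec\rho^{1/8}.
\]
Lemma \ref{frames} (ii) with $q=5/2$ gives $\|\tilde F\|_{L^{5/4}_tL^5_x}\lec\rho^{11/10}$. Interpolating with the weights $1/6$ and $5/6$, we get $\|\tilde F\|_{L^{4/3}_tL^4_x}\lec\rho^{15/16}$. This proves \eqref{goal}.

Next let $\mu<\mu_*$. By \eqref{hi} and $\|v\|_{L^6_tL^3_x}\lec\la^{1/3}$,
\[
\|\tilde F\|_{L^2}\lec N^{1/2}\la^{-1}\mu^{2/3}\rho^{-1/3}\la^{1/3}\sim\rho^{1/6}r^{1/6}.
\]
On $R$ and on $R'$, the points $(\tau,\xi)$ of the mass shell have $|\xi\cdot\om^\perp|\lec\rho$ and $|\tau-\xi\cdot\om|\lec\rho^2/\la$, while $\tau+\xi\cdot\om$ varies by $O(\mu)$. Hence they form sets of diameter $O(\rho)$ in the frame $\ell$. Lemma \ref{frames} (iii) and \eqref{hi} give
\[
\|\check v\|_{L^{10/3}_tL^\infty_x}\lec\rho\,r^{-13/30},\qquad\|\check u\|_{L^p_{t,x}}\lec\rho^{1-3/p}.
\]
Note that $1/p+3/10=3/4$. By Bernstein's inequality in $x$ and H\"older's inequality,
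\[
\|\tilde F\|_{L^{4/3}_tL^4_x}\lec\rho^{2/p-1/2}\|\tilde F\|_{L^{4/3}_tL^p_x}\lec\rho^{2/p-1/2}(\rho/r)^{-1/2}\rho^{2-3/p}r^{-13/30}=\rho^{1-1/p}r^{1/15}.
\]
This proves \eqref{goal} again.

(ii) By \eqref{supp}, only $\rho\sim\rho'$ contributes. Since $\LR{F'_{\nu'},\chi_\nu}=-\LR{F_\nu,\chi'_{\nu'}}$, we may assume $\mu\le\mu'$. Let $\ell=\ell_\nu=(\om,\theta)$. Then $\rho'/\la'\lec\rho/\mu\sim\theta$. So \eqref{h} shows that $h_\ell$ is comparable to one number $N$ for the frequencies of both factors of $F'_{\nu'}$.

We normalize these factors as above and call them $u,v$. Their $\check{\ }$ versions have norm $O(N^{1/4})$ in $L^8_tL^{8/3}_x$. If $\mu'<\mu'_*$, then \eqref{hi} gives $\|\check u\|_{L^4}\lec N^{1/2}r'^{1/2}$. We interpolate this with $\|\check u\|_{L^{10}_tL^{5/2}_x}\lec N^{1/5}$, using the weights $1/6$ and $5/6$, and obtain $\|\check u\|_{L^8_tL^{8/3}_x}\lec N^{1/4}r'^{1/12}$. In all cases, \eqref{norm} yields
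\[
\|B_\ell^{-1}(F'_{\nu'})^\ell\|_{L^4_tL^{4/3}_x}\lec r'^{1/12}c'_{\nu'}.
\]
By (i), $|\LR{F'_{\nu'},\chi_\nu}|\lec(r/\rho)^{1/16}r'^{1/12}c_\nu c'_{\nu'}$. We sum by \eqref{csum}, using $\rho\sim\rho'$.
\end{proof}

By Lemma \ref{atom} (i) and \eqref{csum}, the series
\[
\chi(w,z):=\sum_\nu\chi_\nu
\]
converges absolutely in $E$, hence uniformly in $L^2$, and defines a bilinear map. We say that $w$ is \emph{localized} if it has bounded support in time and in frequency. In that case $\vp_w\in L^1_tL^\infty_x$, and $F(w,z)$ is a finite sum of functions in $L^1_tL^2_x$. The next lemma says that $F$ is the only obstruction to an estimate in $V^2\cap Y^p$.

\begin{lem}\label{tri}
If $w\in Y^2$ is localized and $z_1,z_2\in V^2\cap Y^p$, then
\[
\big|\Lambda(w,z_1,z_2)-\LR{F(w,z_1),z_2}+\LR{F(w,z_2),z_1}\big|\lec\|w\|_{Y^2}\prod_{j=1,2}\big(\|z_j\|_{V^2}+\|z_j\|_{Y^p}\big).
\]
\end{lem}
\begin{proof}
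We decompose into $u_0=P_{\la_0}w_{s_0}$ and $u_j=P_{\la_j}\Pi_{s_j}z_j$. We call the frequencies \emph{separated} if $\min\la_j\le r_0\max\la_j$. In that case $a$ is the index of the lowest frequency, and we take $b=0$ if $a\ne0$. Otherwise we choose the labels so that $s_b=-s_c$, unless all three signs agree. In both cases $\la_b\sim\la_c$ for the nonzero terms. Put $\mu:=\la_a$, $\la:=\max\{\la_b,\la_c\}$ and $r:=\mu/\la$.

Call a term \emph{admissible} if it is bounded by
\[
r^{1/6}\|u_i\|_{V^2}\|u_j\|_{Y^p}\|u_k\|_{Y^p}\qquad\text{for some }\{i,j,k\}=\{0,1,2\}.
\]
For fixed $\la_j,\la_k$, the sum of $r^{1/6}$ over $\la_i$ is $O(\min\{\la_j/\la_k,\la_k/\la_j\}^{1/6})$. By Schur's test, the sum of all admissible terms obeys the desired bound.

Suppose that the frequencies are restricted to sets on which $|\Phi|\ge4H$. The contribution of $Q_{<H}u_a$, $Q_{<H}u_b$, $Q_{<H}u_c$ then vanishes. So, listing the arguments in the order $a,b,c$, the form is the sum of
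\begin{gather*}
J_a:=\Lambda(Q_{\ge H}u_a,u_b,u_c),\qquad J_b:=\Lambda(Q_{<H}u_a,Q_{\ge H}u_b,u_c),\\
J_c:=\Lambda(Q_{<H}u_a,Q_{<H}u_b,Q_{\ge H}u_c).
\end{gather*}
In $J_i$, we estimate $Q_{\ge H}u_i$ in $L^2_{t,x}$ by $H^{-1/2}\|u_i\|_{V^2}$, and the product of the other two factors in $L^2_{t,x}$.

\smallskip
\emph{Case 1: $s_b=s_c$, or the frequencies are not separated and $\min\la_j=1$.} Here $|\Phi|\gec\la$; in the second alternative we use Lemma \ref{res}. We take $H=c_0\la$, so that $\la_0^{-1/2}H^{-1/2}\lec(\mu\la)^{-1/2}$. Then $J_b$ and $J_c$ are admissible by \eqref{HL}. If $r\sim1$, then $J_a$ is admissible by the $L^4$ estimate.

If the frequencies are separated, we cut $u_b$ and $u_c$ into squares of side $\mu$. Each square has $O(1)$ partners, and their velocities are almost opposite unit vectors. Lemma \ref{trans} bounds $J_a$ with the constant $(\mu\la)^{-1/2}\mu^{3/8}\la^{1/4}\le r^{1/4}$. The squares are summed by the definition of $Y^p$.

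\smallskip
\emph{Case 2: the remaining terms.} Now $s_b=-s_c$, and we decompose $(u_b,u_c)$ into tiles. The frequency of $u_a$ may be restricted to $R_a$. If $a=0$, put $\sigma:=\rho/\mu$. If $a\ne0$, we split $u_a$ into two halves. We put $\sigma:=\rho/\mu$ on the half where $s_a\xi_a\cdot\om>0$, and $\sigma:=\max\{1,\rho/\mu\}$ on the other. By Lemma \ref{tile} (ii), we may take $H=c_0\mu\sigma^2\ge d_\mu$.

Since $\Pi^\om\beta\Pi^\om=0$, we have
\[
u_2^T\beta u_1=((1-\Pi^\om)u_2)^T\beta u_1+(\Pi^\om u_2)^T\beta(1-\Pi^\om)u_1,
\]
and $(1-\Pi^\om)u_j=(\Pi_{s_j}-\Pi^\om)u_j$. By Lemma \ref{tile}, this multiplier has norm $O(\rho/\la)$ if $a=0$, and $O(\sigma)$ if $a\ne0$. In both cases, its norm multiplied by $\la_0^{-1/2}H^{-1/2}$ is
\begin{equation}\label{coef}
O\big((\mu\la)^{-1/2}\big).
\end{equation}

For $J_b$ we apply Lemma \ref{tile} (iii). For a fixed $\rho$ and a fixed half, $H$ does not depend on the tile. The contribution of these tiles is at most a constant times
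\[
r^{1/6}\|u_a\|_{V^p}\sum_T\epsilon_TH^{1/2}\|P_{R_b}Q_{\ge H}u_b\|_{L^2}\|P_{R_c}u_c\|_{V^p}\lec r^{1/6}\max_T\epsilon_T\,\|u_a\|_{V^p}\|u_b\|_{V^2}\|u_c\|_{Y^p}.
\]
The numbers $\max_T\epsilon_T$ are summable in $\rho$. So $J_b$ is admissible, and likewise $J_c$. If $r\sim1$, then $J_a$ is admissible by \eqref{coef} and the first bound in Lemma \ref{tile} (iii).

It remains to treat $J_a$ for separated frequencies. First let $a=0$. We fix the tile and sum over $\mu$, without restricting $u_0$ to $R_a$. We have
\[
\|\Omega^{-1/2}Q_{\ge d_\mu}P_\mu w_{s_0}\|_{L^2}\lec\rho^{-1}\|P_\mu w\|_{V^2}.
\]
By orthogonality in $\mu$ and Lemma \ref{tile} (iii), the sum is at most a constant times
\[
\rho^{-1}\|w\|_{Y^2}\|(P_{R_c}u_c)^T\beta P_{R_b}u_b\|_{L^2}\lec\epsilon_T\|w\|_{Y^2}\|P_{R_b}u_b\|_{V^p}\|P_{R_c}u_c\|_{V^p}.
\]
For fixed $\rho$, we sum over the tiles, including all $\la_b\sim\la_c$, by the Cauchy--Schwarz inequality. We then sum over $\rho$, since these tiles are narrow. The result is $O(\|w\|_{Y^2}\|z_1\|_{Y^p}\|z_2\|_{Y^p})$.

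Finally let $a\ne0$. We split $u_b$ and $u_c$ by $1=Q_{<d_\mu}+Q_{\ge d_\mu}$. If one factor carries $Q_{\ge d_\mu}$, we cut $R_b$ and $R_c$ into radial pieces of length $\mu$. We estimate that factor in $L^3_tL^6_x$ as in \eqref{hi}, and the other one in $L^6_tL^3_x$. By \eqref{coef}, we obtain the constant
\[
(\mu\la)^{-1/2}\mu^{2/3}\rho^{-1/3}\la^{1/3}=r^{1/6}\rho^{-1/3},
\]
so these terms are admissible. If both factors carry $Q_{<d_\mu}$, then $Q_{\ge H}$ can be removed from $u_a$, because $d_\mu\le H$ and $|\Phi|\ge4H$. We sum these last terms over the halves, the sign $s_a$, the tiles and $\mu$. By \eqref{F}, they add up to $\LR{F(w,z_1),z_2}$ for $a=2$, and to $-\LR{F(w,z_2),z_1}$ for $a=1$.
\end{proof}

\section{Bilinear estimates}
We define the Duhamel terms by
\begin{align*}
I(G)(t)&:=-i\int_0^te^{-i(t-t')\HH}G(t')\,dt',\\
I_0(\psi_1,\psi_2)_\pm(t)&:=\mp\frac i2\int_0^te^{\mp i(t-t')\Omega}\,\Omega^{-1/2}(\psi_2^T\beta\psi_1)(t')\,dt'.
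\end{align*}
For $w,\psi,\psi_j\in L^\infty_tL^2_x$, we have $\vp_w\beta\psi\in L^\infty_tL^{4/3}_x$ and $\psi_2^T\beta\psi_1\in L^\infty_tL^1_x$. So $I(\vp_w\beta\psi)$ and $I_0(\psi_1,\psi_2)$ are defined in $C(\R;H^{-2})$.

\begin{prop}\label{BE}
Let $w,w'\in Y^2$, $v\in X$ and $z\in Y^p$. Then the functions on the left below belong to $X$, and
\begin{align}
\|I(\vp_w\beta v)-\chi(w,v)\|_X&\lec\|w\|_{Y^2}\|v\|_X,\label{BE1}\\
\|I(\vp_w\beta\chi(w',z))\|_X&\lec\|w\|_{Y^2}\|w'\|_{Y^2}\|z\|_{Y^p}.\label{BE2}
\end{align}
If each of $\psi_1,\psi_2$ is equal to $v_j+\chi(w_j,z_j)$ or to its complex conjugate, then $I_0(\psi_1,\psi_2)\in C(\R;L^2)$ and
\begin{equation}\label{BE3}
\|I_0(\psi_1,\psi_2)\|_{Y^2}\lec\prod_{j=1,2}\big(\|v_j\|_X+\|w_j\|_{Y^2}\|z_j\|_{Y^p}\big).
\end{equation}
\end{prop}
\begin{proof}
We first assume that $w$ is localized, and collect three estimates. By Lemma \ref{tri} and the definition of $Z$,
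\begin{equation}\label{a}
|\Lambda(w,v_1,v_2)|\lec\|w\|_{Y^2}\|v_1\|_X\|v_2\|_X.
\end{equation}
Let $\chi_\nu=\chi_\nu(w',z)$ and $\ell=\ell_\nu$. By \eqref{cov} and H\"older's inequality,
\[
\|\vp_w\beta\chi_\nu\|_{E'_\ell}\le\|\vp_w\|_{L^4_{t,x}}\|B_\ell\chi_\nu^\ell\|_{L^{4/3}_tL^4_x}.
\]
So Lemma \ref{frames} (i), Lemma \ref{atom} (i) and \eqref{csum} give
\begin{equation}\label{b}
\sum_\nu\|\vp_w\beta\chi_\nu\|_{E'_{\ell_\nu}}\lec\|w\|_{Y^2}\|w'\|_{Y^p}\|z\|_{Y^p}.
\end{equation}
Finally, let $u$ and $G$ be as in Lemma \ref{ret}. By \eqref{parts} and the bound for $\chi_\nu$ in $E$, we have $\|u\|_Z\lec\|G\|_{E'_\ell}$. Together with Lemma \ref{ret}, this is the retarded estimate
\begin{equation}\label{c}
\|u\|_X\lec\|G\|_{E'_\ell}\qquad\text{for every frame }\ell.
\end{equation}
Now \eqref{BE2} follows from \eqref{b} and \eqref{c}.

Next we prove \eqref{BE1}. Let $\|w\|_{Y^2}=\|v\|_X=1$, and put
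\[
G:=\vp_w\beta v\in L^1_tL^2_x,\qquad\chi:=\chi(w,v),\qquad u:=I(G)-\chi.
\]
We estimate the four parts of $\|u\|_X$ separately.

For $V^2$ and $Y^p$, note that $\D u=G-F(w,v)$ and $\|u(0)\|_{L^2}\le\|\chi\|_E\lec1$. If $\|z\|_{Y^2}\le1$, then Lemma \ref{tri} gives
\[
|\LR{\D u,z}|\lec1+|\LR{F(w,z),v}|\lec1+\|v\|_Z\lec1.
\]
By Lemma \ref{dual}, $\|u\|_{Y^2}\lec1$.

For $E$, we already know that $\|\chi\|_E\lec1$, and therefore $\|I(G)\|_{L^\infty_tL^2_x}\lec1$. Let $u^-$ be the solution of $\D u^-=G$ which vanishes for large negative $t$. It differs from $I(G)$ by a free solution of norm $O(1)$. For $g\in C_c^\infty$, let $z$ be the solution of $\D z=g$ which vanishes for large positive $t$. By \eqref{a} and \eqref{c},
\[
|\LR{g,u^-}|=|\LR{G,z}|=|\Lambda(w,v,z)|\lec\|z\|_X\lec\|g\|_{E'_\ell}
\]
for every $\ell$. By duality $\|u^-\|_E\lec1$, and so $\|u\|_E\lec1$.

For $Z$, Lemma \ref{atom} (ii) gives $\|\chi\|_Z\lec1$. Let $F'_\nu=F_\nu(w',z')$ with $\|w'\|_{Y^p},\|z'\|_{Y^p}\le1$. By \eqref{parts} and \eqref{b},
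\[
\sum_\nu|\LR{F'_\nu,I(G)}|=\sum_\nu|\LR{\vp_w\beta\chi'_\nu,v}|\lec\|v\|_E\le1.
\]
This proves \eqref{BE1} for localized $w$.

For general $w$, put $w_n:=\mathbf 1_{[-n,n)}(t)P_{\le2^n}w$, so that $\|w_n\|_{Y^2}\lec\|w\|_{Y^2}$. We have $\vp_{w_n}\to\vp_w$ in $L^4_{t,x}$, so the terms $I(\cdots)$ converge in $H^{-2}$ at every time. Each $\chi_\nu(w_n,v)$ converges in $L^2$ at every time, by dominated convergence, since $Q_{<d}$ and $\D^{-1}$ act here through integrable kernels. By Lemma \ref{atom} (i), the same is true for the sum $\chi(w_n,v)$. Lower semicontinuity now gives \eqref{BE1} and \eqref{BE2}. The limits are weakly continuous in $L^2$, and therefore continuous by Proposition \ref{V} (i).

To prove \eqref{BE3}, we apply Lemma \ref{dual} to $P_{\le\la}I_0(\psi_1,\psi_2)$ and let $\la\to\infty$. It suffices to bound $\Lambda(w,\psi_1,\psi_2)$ for localized $w$ with $\|w\|_{Y^2}\le1$. The term containing $v_1$ and $v_2$ is bounded by \eqref{a}. Every other term contains a factor $\chi(w_j,z_j)$ or its conjugate. We apply \eqref{b} to this factor and put the other spinor in $E$. Conjugation is harmless because $B_\ell$ is real. The continuity follows as before.
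\end{proof}

\section{The proof of the main theorem}
Let $(\psi_0,w_0)\in L^2\times L^2$ with $w_{0,-}=\overline{w_{0,+}}$, and put $W(t)w_0:=(e^{-it\Omega}w_{0,+},e^{it\Omega}w_{0,-})$. The integral form of \eqref{red} is
\begin{equation}\label{IE}
\psi=e^{-it\HH}\psi_0+I(\vp_w\beta\psi),\qquad w=W(t)w_0+I_0(\psi,\bar\psi).
\end{equation}
The norm $\|\psi_0\|_{L^2}+\|w_0\|_{L^2}$ is equivalent to the $\mathcal H$ norm of the data in \eqref{DKG}. So Theorem \ref{main} is a consequence of the next two propositions.

\begin{prop}\label{P1}
Let $0<m<2$. There is $\delta>0$ such that the following holds for $\|\psi_0\|_{L^2}+\|w_0\|_{L^2}\le\delta$.\\
(i) (existence) \eqref{IE} has a solution $(\psi,w)\in C(\R;L^2\times L^2)$ of the form $\psi=v+\chi(w,v)$, with
\[
\|v\|_X+\|w\|_{Y^2}+\|\psi\|_E+\|\vp_w\|_{L^4_{t,x}}\lec\|\psi_0\|_{L^2}+\|w_0\|_{L^2}.
\]
(ii) (uniqueness) It is the only solution in $C(\R;L^2\times L^2)$ with $w_-=\overline{w_+}$.\\
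(iii) (continuous dependence) The map $(\psi_0,w_0)\mapsto(\psi,w)$ is Lipschitz continuous with values in $L^\infty(\R;L^2\times L^2)$.
\end{prop}

\begin{prop}[scattering]\label{P2}
For the solution in Proposition \ref{P1}, there exist $(\psi_{\pm\infty},w_{\pm\infty})\in L^2\times L^2$ such that
\[
\|\psi(t)-e^{-it\HH}\psi_{\pm\infty}\|_{L^2}+\|w(t)-W(t)w_{\pm\infty}\|_{L^2}\to0\qquad\text{as }t\to\pm\infty.
\]
They are Lipschitz continuous functions of the data.
\end{prop}

\begin{proof}[Proof of Proposition \ref{P1}]
Let $Y$ be the real Banach space of continuous $w\in Y^2$ with $w_-=\overline{w_+}$. For $(v,w)\in X\times Y$, put $\psi:=v+\chi(w,v)$ and
\begin{align*}
\Psi_1(v,w)&:=e^{-it\HH}\psi_0+\big\{I(\vp_w\beta v)-\chi(w,v)\big\}+I(\vp_w\beta\chi(w,v)),\\
\Psi_2(v,w)&:=W(t)w_0+I_0(\psi,\bar\psi).
\end{align*}
Since $\bar\psi^T\beta\psi$ is real, $\Psi_2$ satisfies the reality condition. The free parts have norm at most $C(\|\psi_0\|_{L^2}+\|w_0\|_{L^2})$ in $X\times Y$. By Proposition \ref{BE}, the rest of $\Psi=(\Psi_1,\Psi_2)$ is a finite sum of bounded real-multilinear maps on $X\times Y$, of degrees $2$, $3$ and $4$. On the ball of radius $2C\delta$, this part therefore has norm $O(\delta^2)$ and Lipschitz constant $O(\delta)$. For small $\delta$, $\Psi$ is a contraction of the ball.

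The fixed point $(v,w)$ depends on the data in a Lipschitz way, and it vanishes for zero data. Adding $\chi(w,v)$ to both sides of $v=\Psi_1(v,w)$, we see that $(\psi,w)$ solves \eqref{IE}. The map $\chi:Y\times X\to E$ is bounded and bilinear, and $\|\cdot\|_{L^\infty_tL^2_x}\le\|\cdot\|_E$. With Lemma \ref{frames} (i), this gives (i) and (iii).

Part (ii) is the theorem of Selberg and Tesfahun \cite{ST}, which states that solutions of \eqref{DKG} are unique in $C([0,T];\mathcal H)$. In particular our solution is the one constructed in \cite{GP}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Both $v$ and $w$ belong to $V^2$. By Proposition \ref{V} (i), the limits
\[
\psi_{\pm\infty}:=\lim_{t\to\pm\infty}e^{it\HH}v(t),\qquad w_{\pm\infty}:=\lim_{t\to\pm\infty}W(-t)w(t)
\]
exist in $L^2$. Each $\chi_\nu(w,v)$ belongs to $L^2_{t,x}$ and has compact Fourier support. It therefore lies in $H^1(\R;L^2)$ and tends to $0$ in $L^2$ as $|t|\to\infty$. The series $\sum_\nu\chi_\nu$ converges in $L^2$ uniformly in $t$, so that
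\[
\|\psi(t)-v(t)\|_{L^2}=\|\chi(w,v)(t)\|_{L^2}\to0\qquad\text{as }|t|\to\infty.
\]
This proves the scattering. The Lipschitz continuity of the limits follows from Proposition \ref{P1} (iii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} I. Bejenaru, \emph{A new resolution space for nonlinear Schr\"odinger equations and applications}, arXiv:2606.13927.
\bibitem{BB} I. Bejenaru and V. Borges, \emph{Global well-posedness and scattering for the massive Dirac--Klein--Gordon system in two dimensions}, preprint, 2025.
\bibitem{BH2} I. Bejenaru and S. Herr, \emph{The cubic Dirac equation: small initial data in $H^{1/2}(\R^2)$}, Comm. Math. Phys. 343 (2016).
\bibitem{BH} I. Bejenaru and S. Herr, \emph{On global well-posedness and scattering for the massive Dirac--Klein--Gordon system}, J. Eur. Math. Soc. 19 (2017), 2445--2467.
\bibitem{BC} N. Bournaveas and T. Candy, \emph{Global well-posedness for the massless cubic Dirac equation}, Int. Math. Res. Not. (2016).
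\bibitem{CH} T. Candy and S. Herr, \emph{Transference of bilinear restriction estimates to quadratic variation norms and the Dirac--Klein--Gordon system}, Anal. PDE 11 (2018).
\bibitem{DFS} P. D'Ancona, D. Foschi and S. Selberg, \emph{Null structure and almost optimal local regularity for the Dirac--Klein--Gordon system}, J. Eur. Math. Soc. 9 (2007).
\bibitem{DFS2} P. D'Ancona, D. Foschi and S. Selberg, \emph{Local well-posedness below the charge norm for the Dirac--Klein--Gordon system in two space dimensions}, J. Hyperbolic Differ. Equ. 4 (2007).
\bibitem{DLMY} S. Dong, K. Li, Y. Ma and X. Yuan, \emph{Global behavior of small data solutions for the 2D Dirac--Klein--Gordon system}, Trans. Amer. Math. Soc. 377 (2024).
\bibitem{GP} A. Gr\"unrock and H. Pecher, \emph{Global solutions for the Dirac--Klein--Gordon system in two space dimensions}, Comm. Partial Differential Equations 35 (2010).
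\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem{HHK2} M. Hadac, S. Herr and H. Koch, Erratum to \cite{HHK}, ibid. 27 (2010).
\bibitem{HTT} S. Herr, D. Tataru and N. Tzvetkov, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\mathbb T^3)$}, Duke Math. J. 159 (2011).
\bibitem{KT} I. Kato and K. Tsugawa, \emph{Scattering and well-posedness for the Zakharov system at a critical space in four and more spatial dimensions}, Differential Integral Equations 30 (2017).
\bibitem{KSV} R. Killip, B. Stovall and M. Visan, \emph{Scattering for the cubic Klein--Gordon equation in two space dimensions}, Trans. Amer. Math. Soc. 364 (2012).
\bibitem{KoT} H. Koch and D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005).
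\bibitem{OSTTW} R. Oberlin, A. Seeger, T. Tao, C. Thiele and J. Wright, \emph{A variation norm Carleson theorem}, J. Eur. Math. Soc. 14 (2012).
\bibitem{Sch} T. Schottdorf, \emph{Global existence without decay for quadratic Klein--Gordon equations}, preprint, 2012.
\bibitem{ST} S. Selberg and A. Tesfahun, \emph{Unconditional uniqueness in the charge class for the Dirac--Klein--Gordon equations in two space dimensions}, NoDEA Nonlinear Differential Equations Appl. 20 (2013).
\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{Ta} D. Tataru, \emph{On global existence and scattering for the wave maps equation}, Amer. J. Math. 123 (2001).
\bibitem{W} X. Wang, \emph{On global existence of 3D charge critical Dirac--Klein--Gordon system}, Int. Math. Res. Not. (2015).
\end{thebibliography}

\end{document}
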